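\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\va}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}
\begin{document}

\title[On the motion of vortex filaments]{On the motion of vortex filaments in the Heisenberg and Gross--Pitaevskii models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that well-prepared vortex filaments of arbitrary shape move by binormal curvature, both for classical solutions of the Heisenberg spin model and for the Gross--Pitaevskii equation. The results hold in all dimensions $n\geq 3$, with explicit rates, for as long as the limiting filament stays smooth and embedded.
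\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The first of the two models studied here is the classical Heisenberg model, or Schr\"odinger map equation,
\begin{equation}\label{Heis}
\partial_ts=s\times\Delta s,\qquad s:\R^n\times I\to\mathbb{S}^2.
\end{equation}
Data that are small in the critical Sobolev space lead to global solutions \cite{BeIoKeTa}. For large data the general theory is perturbative. For instance, Bejenaru, Ionescu, and Kenig \cite{BeIoKe} proved, for several related planar spin models, that a solution is stable for as long as its critical scattering norm is bounded. A theorem of this type does not say what a large solution does, and its hypothesis can fail: already in the plane, solutions of \eqref{Heis} can blow up \cite{MeRaRo}, \cite{Pe}, \cite{JeXuYuZh} or fail to scatter \cite{ChHa}, \cite{We}.

We prove a large-data stability theorem of a different kind, which uses neither symmetry nor dispersion. It identifies the motion of all solutions whose energy and topological charge are concentrated on a submanifold of codimension two. The same argument applies to the Gross--Pitaevskii equation, where it proves the vortex filament conjecture for well-prepared data.

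We describe first the limiting motion. Let $n\geq3$ and let $\Sigma\subset\R^n$ be a smooth compact oriented submanifold of dimension $n-2$, without boundary. We denote by $|\Sigma|$ its volume, by $H$ its mean curvature vector, and by $(n_1,n_2)$ a local orthonormal normal frame which completes positive tangent frames to positive frames of $\R^n$. Let $J$ be the matrix that vanishes on the tangent space and satisfies $Jn_1=n_2$, $Jn_2=-n_1$, and set
\begin{equation*}
\nu=n_1+in_2,\qquad\Omega=n_1\otimes n_2-n_2\otimes n_1={}^tJ.
\end{equation*}
A change of frame multiplies $\nu$ by a phase and leaves $J$ and $\Omega$ unchanged.

A \emph{filament flow} on $[0,T]$ is a smooth family $\Gamma_t$ of such submanifolds whose normal velocity $v$ satisfies
\begin{equation}\label{smcf}
v=JH.
\end{equation}
This is the skew, or binormal, mean curvature flow. It is locally well-posed for smooth data, see \cite{So}. When $n=3$ it is the binormal flow of closed curves parametrized by arclength,
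\begin{equation}\label{binormal}
\partial_t\gamma=\partial_\sigma\gamma\times\partial_\sigma^2\gamma.
\end{equation}
We allow the connected components $\Gamma^1_t,\ldots,\Gamma^N_t$ to carry integer multiplicities $d_1,\ldots,d_N\geq1$. Since $H\cdot JH=0$, the volumes $|\Gamma^a|=|\Gamma^a_t|$ do not depend on $t$. We define
\begin{equation}\label{hGamma}
L=\sum_{a=1}^Nd_a|\Gamma^a|,\qquad h_{\Gamma_t}=\sum_{a=1}^Nd_a\,(\overline{\nu}\otimes\nu)\,\HH^{n-2}|_{\Gamma^a_t},\qquad\om_{\Gamma_t}=\Im h_{\Gamma_t},
\end{equation}
and $\rho(x,t)=\mathrm{dist}(x,\Gamma_t)$. Notice that $\Im(\overline\nu\otimes\nu)=\Omega$, so $\om_{\Gamma_t}$ is the $2$-form dual to the filament.

For two matrices we write $\mathbf{A}:\BB=\sum_{j,l}A_{jl}B_{jl}$. We fix a ball $B_R$ that contains the set $\{\rho(\cdot,t)\leq1\}$ for all $t\in[0,T]$, and we measure matrix-valued measures $h$ in the weak norms
\begin{equation*}
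\|h\|_{-m}=\sup\Big\{\Big|\int\BB:h\Big|\,:\,\BB\in C^\infty_c(B_R),\ \|\BB\|_{C^m}\leq1\Big\},\qquad m=1,2.
\end{equation*}

To a spin field $s$ we associate the Hermitian matrix $h[s]=g+i\om$, where
\begin{equation}\label{hs}
g_{jl}=\partial_js\cdot\partial_ls,\qquad\om_{jl}=s\cdot(\partial_js\times\partial_ls).
\end{equation}
The $2$-form $\om$ is the topological density, or vorticity. In terms of the differentiated fields $\psi_j$ of \cite{BeIoKe}, the entries of $h[s]$ are the gauge-invariant products $\overline{\psi_j}\psi_l$.

Nothing in \eqref{Heis} prevents the core of a thin filament from collapsing. For this reason we treat \eqref{Heis} together with its regularizations
\begin{equation}\label{reg}
\partial_ts+\alpha\,s\times\partial_ts=s\times\LL s,\qquad\LL=\Delta-\delta(-\Delta)^k,
\end{equation}
where $\alpha,\delta\in[0,1]$ and $k>n/2+1$ is a fixed integer. The associated energy is
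\begin{equation*}
E_\delta(s)=\frac12\int_{\R^n}|\nabla s|^2+\delta|\nabla^ks|^2\,dx.
\end{equation*}
A solution on $I$ is \emph{classical} if $s-Q\in C^1(I:H^m)$ for some $Q\in\mathbb{S}^2$ and all $m$.

\begin{theorem}\label{thm1}
(a) Assume $\Gamma$ is a filament flow on $[0,T]$. There is a constant $C=C(\Gamma,R,k)$ with the following property. Let $\alpha,\delta,\eta\in[0,1]$, and let $s$ be a classical solution of \eqref{reg} on an interval $[0,T']\subseteq[0,T]$ such that
\begin{equation}\label{data1}
E_\delta(s(0))\leq4\pi L+\eta,\qquad\|\om[s(0)]-4\pi\om_{\Gamma_0}\|_{-2}\leq\eta.
\end{equation}
Then, for any $t\in[0,T']$,
\begin{equation}\label{concl1}
\|h[s(t)]-4\pi h_{\Gamma_t}\|_{-1}^2+\int_{\R^n}\min(\rho^2,1)|\nabla s(t)|^2\,dx\leq C(\eta+\alpha+\delta).
\end{equation}

(b) If $\alpha,\delta>0$, then any map $f:\R^n\to\mathbb{S}^2$ with $f-Q\in\bigcap_mH^m$ is the initial value of a classical solution of \eqref{reg} on $[0,\infty)$.
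\end{theorem}

For the Heisenberg model itself, $\alpha=\delta=0$, the bound \eqref{concl1} holds for as long as the solution is classical, and we do not claim that this lasts until time $T$. With any positive regularization, however small, it holds on all of $[0,T]$ with the same constant. Vortex rings in ferromagnets were studied numerically and by formal methods in \cite{Co} and \cite{Su}. We do not know of an earlier derivation of \eqref{smcf} from \eqref{Heis}.

The second model is the Gross--Pitaevskii equation, on the time scale of the filament motion,
\begin{equation}\label{GP}
i|\log\va|\,\partial_tu+\Delta u=\va^{-2}W'(|u|^2)u,\qquad u:\R^n\times I\to\C.
\end{equation}
We assume that $W\in C^\infty([0,\infty))$, $W(1)=0$, and $W(r^2)\geq c(1-r)^2$ for some $c>0$ and all $r\geq0$. The usual cubic equation corresponds to $W(y)=(1-y)^2/2$. We define
\begin{equation*}
\mathcal{E}_\va(u)=\frac{1}{2|\log\va|}\int_{\R^n}|\nabla u|^2+\va^{-2}W(|u|^2)\,dx
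\end{equation*}
and $h_\va[u]=g+i\om$, where
\begin{equation}\label{hu}
g_{jl}=|\log\va|^{-1}\Re(\overline{\partial_ju}\,\partial_lu),\qquad\om_{jl}=\Im(\overline{\partial_ju}\,\partial_lu).
\end{equation}
A solution on $[0,T]$ is \emph{strong} if $u-1\in C([0,T]:H^2)\cap C^1([0,T]:L^2)$ and $\mathcal{E}_\va(u(t))\leq\mathcal{E}_\va(u(0))<\infty$. Data in $1+H^2$ lead to global strong solutions of the cubic equation when $n=3$, see \cite{BeSa}, \cite{Ge}. The same is true in all dimensions if the nonlinearity is globally Lipschitz, for example if $W(y)=(\sqrt{1+y}-\sqrt2)^2$.

\begin{theorem}\label{thm2}
Assume $\Gamma$ is a filament flow on $[0,T]$. There are constants $C$ and $\va_0>0$, depending on $\Gamma$, $R$, and $W$, with the following property. Let $\va\in(0,\va_0]$, $\eta\in[0,1]$, and let $u$ be a strong solution of \eqref{GP} on $[0,T]$ such that
\begin{equation}\label{data2}
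\mathcal{E}_\va(u(0))\leq\pi L+\eta,\qquad\|\om[u(0)]-\pi\om_{\Gamma_0}\|_{-2}\leq\eta.
\end{equation}
Then, for any $t\in[0,T]$,
\begin{equation}\label{concl2}
\|h_\va[u(t)]-\pi h_{\Gamma_t}\|_{-1}^2+\int_{\R^n}\min(\rho^2,1)\frac{|\nabla u(t)|^2}{|\log\va|}\,dx\leq C\Big(\eta+\frac{\log|\log\va|}{|\log\va|}\Big).
\end{equation}
\end{theorem}

In the physical case the theorem takes the following form.

\begin{corollary}\label{cor}
Let $\gamma$ be a smooth closed solution of \eqref{binormal} of length $L$, whose image $\Gamma_t$ is embedded for $t\in[0,T]$. Let $u_\va$ solve the cubic Gross--Pitaevskii equation with data in $1+H^2(\R^3)$, and assume that $\mathcal{E}_\va(u_\va(0))\to\pi L$ as $\va\to0$. If the convergence
\begin{equation*}
\tfrac12\,\mathrm{curl}\,\Im(\overline{u_\va}\nabla u_\va)(t)\to\pi\,\partial_\sigma\gamma\,\HH^1|_{\Gamma_t}\qquad\text{in }\mathcal{D}'(\R^3)
\end{equation*}
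holds at $t=0$, then it holds for every $t\in[0,T]$.
\end{corollary}

The conjecture that the vortices of \eqref{GP} follow \eqref{smcf} is stated by Jerrard \cite{Je}, who proved it for round spheres of multiplicity one and obtained partial results for other data. Further special geometries are treated in \cite{BeOrSm} (travelling rings), \cite{Ch} (helices), \cite{JeSm2} (coaxial rings), and \cite{JeSm3} (nearly parallel filaments). See \cite{CoJe} and \cite{LiXi} for point vortices in the plane. To our knowledge the conjecture was open for filaments of general shape.

The hypotheses \eqref{data1} and \eqref{data2} say that the data have, to leading order, only the energy required by their vorticity. They impose no particular profile on the core, and they can be met for any initial filament.

\begin{proposition}\label{data}
Assume that all the multiplicities are equal to $1$. For $\va\in(0,1/2]$ there are smooth maps $f_\va:\R^n\to\mathbb{S}^2$ and $u_{0,\va}:\R^n\to\C$, with $f_\va$ constant and $u_{0,\va}=1$ outside a compact set, such that
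\begin{itemize}
\item $f_\va$ satisfies \eqref{data1} with $\eta=C(\va^2|\log\va|+\delta\va^{2-2k})$;
\item $u_{0,\va}$ satisfies \eqref{data2} with $\eta=C/|\log\va|$.
\end{itemize}
\end{proposition}

For these data, and for $\alpha\leq\va^2$ and $\delta\leq\va^{2k}$, Theorem \ref{thm1} locates a filament of thickness $\va$ with an error $O(\va|\log\va|^{1/2})$. Our results say nothing about the motion after a self-intersection. They also do not address the large-data regularity problem for \eqref{Heis}.

We now describe the plan of the paper. In section \ref{law} we recall that in both models the vorticity $\om$ is driven by the stress $g$ through the same linear identity. This identity is known, see \cite{PaTo} for ferromagnets and \cite{Je} for the Gross--Pitaevskii equation. It does not form a closed system, since $g$ is not determined by $\om$.

In section \ref{stability} we show that the positivity of the Hermitian matrix $g+i\om$ is enough to close it. We compare the energy with the integral of $\om$ against a $2$-form adapted to the moving filament. This relative energy, and the basic choice $(1-\Lambda\rho^2)\Omega$ of the $2$-form, are due to Jerrard and Smets \cite{JeSm1}, who proved weak-strong uniqueness for binormal flows of varifolds in $\R^3$. It was applied to the Euler equations, under a concentration hypothesis, by Jerrard and Seis \cite{JeSe}; see also \cite{FiHeLaSi} for related calibrations of mean curvature flow.

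For a varifold the stress is isotropic in the normal plane. For a field it need not be. An elliptic deformation of the core of size $b$ costs energy $O(b^2)$ but changes the stress by $O(b)$. The basic $2$-form therefore gives only $\mathcal{R}'\lesssim\mathcal{R}^{1/2}$ for the relative energy $\mathcal{R}$, which does not propagate smallness. The new step is Lemma \ref{calib}. We add two quadratic corrections to the $2$-form, and these remove all the linear terms, for every nonnegative Hermitian matrix at once.

In section \ref{proof1} we prove Theorem \ref{thm1}. Here the positivity of $h$ is pointwise; it is the inequality of Belavin and Polyakov \cite{BePo}. In section \ref{proof2} we prove Theorem \ref{thm2}. There the positivity holds only asymptotically, as a consequence of the product estimate of Sandier and Serfaty \cite{SaSe}. We derive a quantitative version from the Jacobian estimate of Jerrard and Soner \cite{JeSo}.

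In section \ref{weak} we construct global weak solutions of \eqref{smcf}, with weak-strong uniqueness, in all dimensions. Proposition \ref{data} is proved in appendix \ref{appendix}.

\section{The vorticity law}\label{law}

Repeated indices are summed from $1$ to $n$, and $z^*={}^t\overline{z}$. We identify an antisymmetric matrix $\om$ with the form $\sum_{j<l}\om_{jl}\,dx_j\wedge dx_l$. A \emph{test form} is a real antisymmetric matrix $\Theta\in C_c^\infty(\R^n\times[0,T])$. Given a test form we define a vector field $V=V[\Theta]$ and a Hermitian matrix $\MM=\MM[\Theta]$ by
\begin{equation}\label{defM}
V_l=\partial_j\Theta_{jl},\qquad M_{jl}=\partial_jV_l+\partial_lV_j+i\,\partial_t\Theta_{jl}.
\end{equation}
Clearly $\dv V=0$. For any Hermitian matrix $h=g+i\om$ we have
\begin{equation}\label{pair}
\MM:h=2\,\partial_jV_l\,g_{jl}-\partial_t\Theta:\om,\qquad(I+i\Theta):h=\tr g-\Theta:\om.
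\end{equation}
Notice also that $\BB:(\overline{z}\otimes z)=z^*\BB z$ for $z\in\C^n$.

\begin{proposition}\label{vort}
(a) Assume $s$ is a classical solution of \eqref{reg} and $h=h[s]$. Then $h\geq0$, $d\om=0$, and
\begin{equation}\label{energy}
E_\delta(s(t))+\alpha\int_0^t\|\partial_ts\|_{L^2}^2\,dt'=E_\delta(s(0)).
\end{equation}
In addition, for any test form $\Theta$,
\begin{equation}\label{law1}
\frac{d}{dt}\int\Theta:\om=-\int\MM:h-2\alpha\int\partial_ts\cdot V_l\partial_ls-2\delta\int\nabla^ks\cdot\nabla^k(V_l\partial_ls).
\end{equation}

(b) Assume $u$ is a strong solution of \eqref{GP} and $h=h_\va[u]$. Then $g\geq0$, $d\om=0$, and, for any test form $\Theta$,
\begin{equation}\label{law2}
\frac{d}{dt}\int\Theta:\om=-\int\MM:h.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{vort}]
(a) At a given point choose a unit vector $e\perp s$ and set $\psi_j=e\cdot\partial_js+i(s\times e)\cdot\partial_js$. Then $h=\overline\psi\otimes\psi\geq0$. The equation \eqref{reg} says that $\alpha\partial_ts-s\times\partial_ts$ is the tangential part of $\LL s$. Taking the inner product with $\partial_ts$ gives \eqref{energy}.

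The pullback by $s$ of the area form of $\mathbb{S}^2$ is closed in space-time. Thus $d\om=0$ and $\partial_t\om_{jl}=\partial_j\om_{0l}-\partial_l\om_{0j}$, where
\begin{equation*}
\om_{0l}=(s\times\partial_ts)\cdot\partial_ls=(\alpha\partial_ts-\LL s)\cdot\partial_ls.
\end{equation*}
It follows that
\begin{equation}\label{law3}
\frac{d}{dt}\int\Theta:\om=\int\partial_t\Theta:\om-2\int V_l\,\om_{0l}.
\end{equation}
Since $\Delta s\cdot\partial_ls=\partial_jg_{jl}-\frac12\partial_l\tr g$ and $\dv V=0$, we have $-\int V_l\,\Delta s\cdot\partial_ls=\int\partial_jV_l\,g_{jl}$. The identity \eqref{law1} follows from \eqref{pair}.

(b) The form $2\om$ is the differential of $\Im(\overline u\,du)$, so $d\om=0$ and
\begin{equation}\label{current}
\int\Theta:\om=-\int V_l\,\Im(\overline u\,\partial_lu).
\end{equation}
We differentiate in time and use $\dv V=0$. This gives \eqref{law3}, now with
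\begin{equation*}
\om_{0l}=\Im(\overline{\partial_tu}\,\partial_lu)=-\partial_jg_{jl}+\frac12\partial_l\Big(\tr g+\frac{W(|u|^2)}{\va^2|\log\va|}\Big).
\end{equation*}
The gradient does not contribute, and \eqref{law2} follows.
\end{proof}

\section{Calibrations and stability}\label{stability}

In this section $\Gamma$ is a fixed filament flow on $[0,T]$. Both main theorems follow from the next proposition, which makes no reference to the underlying field.

\begin{proposition}\label{main}
Let $\theta>0$, $K\geq1$, $\kappa\in[0,K]$, and $T'\in(0,T]$. Let $h(t)=g(t)+i\om(t)$, $t\in[0,T']$, be a weakly measurable family of finite Hermitian matrix-valued measures on $\R^n$, with $g(t)\geq0$ and $d\om(t)=0$. Assume that there is a number $E_0$ such that
\begin{equation}\label{hyp1}
E_0\leq\theta L+\kappa,\qquad\|\om(0)-\theta\om_{\Gamma_0}\|_{-2}\leq\kappa,
\end{equation}
and such that the following hold for any $t\in[0,T']$:

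(i) $D(t):=E_0-\frac12\int\tr g(t)\geq0$;

(ii) for any Hermitian $\BB\in C_c^\infty(B_{2R})$ with $\BB\geq0$,
\begin{equation}\label{hyp2}
\int\BB:h(t)\geq-\kappa\|\BB\|_{C^1};
\end{equation}

(iii) for any test form $\Theta$,
\begin{equation}\label{hyp3}
\Big|\Big[\int\Theta:\om\Big]_0^t+\int_0^t\!\!\int\MM[\Theta]:h\Big|\leq K\|\Theta\|_{C^{k+1}}\Big(\kappa+\sqrt{\kappa D(t)}+\int_0^tD\Big).
\end{equation}
Then, for any $t\in[0,T']$,
\begin{equation}\label{concl}
\|h(t)-\theta h_{\Gamma_t}\|_{-1}^2+\int\min(\rho^2,1)\tr g(t)+D(t)\leq C\kappa,
\end{equation}
where $C=C(\Gamma,R,k,\theta,K)$. If the assumptions on $h(t)$ hold only for almost every $t$, then so does \eqref{concl}.
\end{proposition}

\subsection{Construction of the calibration}

For $x$ close to $\Gamma_t$ let $p(x,t)\in\Gamma_t$ be the nearest point and let $y=x-p$, so that $\rho=|y|$. The functions $p$ and $y$ are smooth in $(x,t)$. Objects defined on $\Gamma_t$, such as $\nu$ and $\Omega$, are extended by composition with $p$. We denote by $P_T$ and $P_N$ the orthogonal projections on the tangent and normal spaces.

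Since $\Omega\nu=i\nu$, the Hermitian matrix $I+i\Omega$ has the eigenvalue $0$ on $\nu$, the eigenvalue $2$ on $\overline\nu$, and the eigenvalue $1$ on the tangent space. For $z\in\C^n$ we write $z=z_0\nu+z'$, with $z_0\in\C$ and $\nu^*z'=0$. Then
\begin{equation}\label{gap}
|z'|^2\leq z^*(I+i\Omega)z\leq2|z|^2.
\end{equation}

\begin{lemma}\label{calib}
There are constants $c,C>0$ and test forms $\Theta^1,\ldots,\Theta^N$, with disjoint supports contained in $B_R\times[0,T]$, such that $\Theta^a=\Omega$ on $\Gamma^a_t$ and the matrix $\PP=I+i\sum_a\Theta^a$ satisfies
\begin{equation}\label{coer}
\PP\geq c\min(\rho^2,1)I\ \text{ everywhere},\qquad z^*\PP z\geq c|z'|^2\ \text{ if }\rho\leq c,
\end{equation}
and
\begin{equation}\label{key}
-C\PP\leq\MM[\Theta^a]\leq C\PP\quad\text{ on }\R^n\times[0,T],\qquad a=1,\ldots,N.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{calib}]
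The construction takes place in an arbitrarily thin tube around each component, so we may assume that $N=1$. We look for $\Theta$ in the form
\begin{equation}\label{ansatz}
\Theta=\chi(\rho)\Theta^\flat,\qquad\Theta^\flat=(1-\Lambda\rho^2+y\cdot Sy)\,\Omega+\rho^2(A-{}^tA).
\end{equation}
Here $S=P_NSP_N$ is a real symmetric traceless matrix and $A=P_TAP_N$ is a real matrix, both defined on $\Gamma_t$ and smooth, and $\Lambda$ is a constant. The smooth function $\chi$ takes values in $[0,1]$, equals $1$ on $[0,r_0/2]$, and vanishes on $[r_0,\infty)$.

\medskip
\textbf{Step 1.} We choose $S$ and $A$, independently of $\Lambda$, such that $\MM=\MM[\Theta]$ satisfies
\begin{equation}\label{zero}
\MM\nu=0\qquad\text{ on }\Gamma_t.
\end{equation}
Let $V^0=V[\Omega]$ and $\MM^0=\MM[\Omega]$, defined near $\Gamma_t$ by \eqref{defM}. The vectors $n_1,n_2$ are constant in the normal directions, and $\dv n_j=-H\cdot n_j$ on $\Gamma_t$. Therefore, on $\Gamma_t$,
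\begin{equation*}
V^0=(\dv n_1)n_2-(\dv n_2)n_1=-JH.
\end{equation*}
This field is normal, so its tangential divergence is $-H\cdot V^0=0$. Since also $\dv V^0=0$, the real part of $P_N\MM^0P_N$ is traceless. The imaginary part is $P_N(\partial_t\Omega)P_N=\frac12(\partial_t\Omega:\Omega)\Omega$, which vanishes because $\Omega:\Omega=2$ identically. Thus $P_N\MM^0P_N$ is real, symmetric, and traceless on $\Gamma_t$.

The difference $\Theta^\flat-\Omega$ vanishes to second order on $\{\rho=0\}$, so its time derivative is zero there. Using ${}^t\Omega=J$ and ${}^tAy=0$ we compute
\begin{equation*}
V[\Theta^\flat-\Omega]=2JSy-2\Lambda Jy-2Ay+O(\rho^2).
\end{equation*}
The matrix $J$ is antisymmetric. Multiplication by $J$ preserves the symmetric traceless matrices of the normal plane, so $JS$ is symmetric. It follows that
\begin{equation*}
\MM=\MM^0+4JS-2(A+{}^tA)\qquad\text{ on }\Gamma_t.
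\end{equation*}
We define
\begin{equation*}
S=\tfrac14J\,P_N\MM^0P_N,\qquad A=\tfrac12\Re\big(P_T\MM^0\nu\nu^*\big).
\end{equation*}
These matrices do not depend on the choice of the frame. Since $J^2=-P_N$, the first definition gives $P_N\MM P_N=0$. Since $\nu^*\nu=2$ and ${}^t\nu\nu=0$, the second gives $2A\nu=P_T\MM^0\nu$, hence $P_T\MM\nu=0$. This proves \eqref{zero}.

\medskip
\textbf{Step 2.} We choose $\Lambda$ and $r_0$. Let $\Lambda=1+\sup(|S|+2|A|)$, in the operator norm. Take $r_0$ so small that $p$ is smooth and $f=1-\Lambda\rho^2+y\cdot Sy\geq1/2$ for $\rho\leq r_0$. In this region
\begin{equation*}
I+i\Theta^\flat=f(I+i\Omega)+(1-f)I+i\rho^2(A-{}^tA)\geq\tfrac12(I+i\Omega)+\rho^2I.
\end{equation*}
Since $\PP=\chi(I+i\Theta^\flat)+(1-\chi)I$, the bounds \eqref{coer} follow from \eqref{gap}.

\medskip
\textbf{Step 3.} We show that
\begin{equation}\label{first}
\nu^*(Y_j\partial_j\MM)\nu=0\qquad\text{ on }\Gamma_t,\text{ for any normal vector }Y.
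\end{equation}
This is the only step that uses the equation \eqref{smcf}. For any compact oriented submanifold $\Sigma$ of codimension two let
\begin{equation*}
\mathcal{R}_t[\Sigma]=\int_\Sigma\nu_\Sigma^*\,\PP(t)\,\nu_\Sigma=2|\Sigma|-\int_\Sigma\Theta(t):\Omega_\Sigma.
\end{equation*}
By Step 2 we have $\mathcal{R}_t[\Sigma]\geq0$, and clearly $\mathcal{R}_t[\Gamma_t]=0$. Under a deformation with normal velocity $w$, the first variation of $|\Sigma|$ is $-\int_\Sigma H\cdot w$. By Stokes' theorem, the first variation of $\int_\Sigma\Theta:\Omega_\Sigma$ is $2\int_\Sigma V\cdot Jw$. Also, since $\dv V=0$,
\begin{equation*}
\int_\Sigma V\cdot H=-\int_\Sigma\dv_\Sigma V=\int_\Sigma\tr(P_N\nabla V).
\end{equation*}
Consequently, if a smooth family $\Sigma_t$ has normal velocity $JH$ at the single time $t_0$, then, using \eqref{pair},
\begin{equation}\label{deriv}
\frac{d}{dt}\mathcal{R}_t[\Sigma_t]\Big|_{t=t_0}=\int_{\Sigma_{t_0}}\big(2V\cdot H-\partial_t\Theta:\Omega_\Sigma\big)=\int_{\Sigma_{t_0}}\nu_\Sigma^*\,\MM(t_0)\,\nu_\Sigma.
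\end{equation}

Fix now $t_0\in[0,T]$ and a smooth normal field $Y$ on $\Gamma_{t_0}$. Let $X_t:\Gamma_{t_0}\to\Gamma_t$ be the parametrization with $X_{t_0}=\mathrm{id}$ and $\partial_tX_t=JH$. For small $\sigma$ let $v^\sigma$ be the field $JH$ of the submanifold $(\mathrm{id}+\sigma Y)(\Gamma_{t_0})$, regarded as a function on $\Gamma_{t_0}$. For $(\sigma,t)$ close to $(0,t_0)$ let $\Sigma^\sigma_t$ be the image of
\begin{equation*}
X_t+\sigma Y+(t-t_0)(v^\sigma-v^0).
\end{equation*}
Then $\Sigma^0_t=\Gamma_t$, and for each $\sigma$ the family $\Sigma^\sigma_t$ has velocity $JH$ at time $t_0$.

The smooth function $F(\sigma,t)=\mathcal{R}_t[\Sigma^\sigma_t]$ is nonnegative and vanishes when $\sigma=0$. Hence $\partial_\sigma F(0,t)=0$ for all $t$ close to $t_0$, and so $\partial_\sigma\partial_tF(0,t_0)=0$. On the other hand, $\partial_tF(\sigma,t_0)$ is given by \eqref{deriv}. When we differentiate that formula at $\sigma=0$, the variations of $\nu_\Sigma$ and of the volume element do not contribute, because $\MM\nu=0$ and $\nu^*\MM=0$ on $\Gamma_{t_0}$. Therefore
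\begin{equation*}
\int_{\Gamma_{t_0}}\nu^*(Y_j\partial_j\MM)\nu=0.
\end{equation*}
Since $Y$ is arbitrary, this proves \eqref{first}.

\medskip
\textbf{Step 4.} We use Taylor's formula along the normal segments, on which $\nu$ is constant. By \eqref{zero} and \eqref{first} we have $|\MM\nu|\lesssim\rho$ and $|\nu^*\MM\nu|\lesssim\rho^2$. Thus, for $\rho\leq c$,
\begin{equation*}
|z^*\MM z|\lesssim\rho^2|z_0|^2+\rho|z_0||z'|+|z'|^2\lesssim z^*\PP z.
\end{equation*}
For $\rho\geq c$ the matrix $\MM$ is bounded and $\PP\gtrsim I$. This proves \eqref{key}.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

We notice first that \eqref{hyp2} extends to any smooth Hermitian $\BB\geq0$ which is a constant multiple of $I$ outside $B_R$:
\begin{equation}\label{pos}
\int\BB:h(t)\geq-C\kappa\|\BB\|_{C^1}.
\end{equation}
Indeed, let $\chi_R\in C_c^\infty(B_{2R})$ take values in $[0,1]$ and equal $1$ on $B_R$. We apply \eqref{hyp2} to $\chi_R\BB$, and observe that $(1-\chi_R)\BB:h\geq0$ because $g\geq0$.

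With $\Theta^a$ and $\PP$ as in Lemma \ref{calib}, we define
\begin{equation*}
m_a(t)=\frac12\int\Theta^a:\om,\qquad r(t)=\frac12\int\PP:h,\qquad G(t)=\sum_{a=1}^N\big|m_a(t)-\theta d_a|\Gamma^a|\big|.
\end{equation*}
The function $G$ is bounded, by \eqref{pos} applied to $I\pm i\Theta^a$. Moreover $G(0)\lesssim\kappa$, by \eqref{hyp1}. Using \eqref{pair},
\begin{equation*}
D+r=E_0-\sum_am_a\leq G+\kappa.
\end{equation*}
Since $D\geq0$, and $r\geq-C\kappa$ by \eqref{pos}, it follows that
\begin{equation}\label{Dr}
D(t)+|r(t)|\lesssim G(t)+\kappa.
\end{equation}

By \eqref{key} we may apply \eqref{pos} to $C\PP\pm\MM[\Theta^a]$. This gives
\begin{equation*}
\Big|\int\MM[\Theta^a]:h\Big|\lesssim|r|+\kappa\lesssim G+\kappa.
\end{equation*}
We insert these bounds in \eqref{hyp3}, with $\Theta=\Theta^a$, and obtain
\begin{equation*}
G(t)\lesssim\kappa+\sqrt{\kappa G(t)}+\int_0^tG.
\end{equation*}
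After absorbing the square root, Gronwall's inequality and \eqref{Dr} show that
\begin{equation}\label{small}
G(t)+D(t)+|r(t)|\lesssim\kappa.
\end{equation}

Let $\widetilde\rho$ be a smooth function comparable to $\min(\rho^2,1)$ and constant outside $B_R$. By \eqref{coer} we have $\PP-c'\widetilde\rho I\geq0$ for some $c'>0$. The bound on the second term in \eqref{concl} now follows from \eqref{pos} and \eqref{small}.

It remains to bound the first term in \eqref{concl}, and for this we use $d\om=0$. Fix $t$ and $\BB\in C_c^\infty(B_R)$ with $\|\BB\|_{C^1}\leq1$; we may assume that $\BB$ is Hermitian. Let $\phi=\nu^*\BB\nu$ on $\Gamma_t$, and let $\phi_a$ be the mean of $\phi$ on $\Gamma^a_t$. By solving a Poisson equation on each component we find a smooth $(n-3)$-form $\beta$ on $\Gamma_t$ such that
\begin{equation*}
d\beta=(\phi-\phi_a)\,\mathrm{vol}\ \text{ on }\Gamma^a_t,\qquad\|\beta\|_{C^1}+\|d\beta\|_{C^1}\lesssim1,
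\end{equation*}
uniformly in $t$. Define the real antisymmetric matrix $\Phi$ by requiring that
\begin{equation*}
(\Phi:\xi)\,dx_1\wedge\ldots\wedge dx_n=d\big(\chi(\rho)\,p^*\beta\big)\wedge\xi
\end{equation*}
for all $2$-forms $\xi$. Then $\|\Phi\|_{C^1}\lesssim1$ and $\Phi:\Omega=\phi-\phi_a$ on $\Gamma^a_t$. Since $\om$ is closed, $\int\Phi:\om=0$.

The Hermitian matrix
\begin{equation*}
\BB'=\BB+i\Phi+\frac i2\sum_a\phi_a\Theta^a
\end{equation*}
is bounded in $C^1$ and satisfies $\nu^*\BB'\nu=0$ on $\Gamma_t$. Therefore $|z^*\BB'z|\lesssim|z|(\rho|z|+|z'|)$ near $\Gamma_t$. By \eqref{coer} we get $|z^*\BB'z|\lesssim|z|(z^*\PP z)^{1/2}$ everywhere, that is,
\begin{equation*}
\pm\BB'\leq C(\lambda I+\lambda^{-1}\PP)\qquad\text{ for any }\lambda>0.
\end{equation*}
Using \eqref{pos} and \eqref{small} we obtain $|\int\BB':h|\lesssim\lambda+\lambda^{-1}\kappa$. Optimizing in $\lambda$ gives $|\int\BB':h|\lesssim\sqrt\kappa$. Finally,
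\begin{equation*}
\int\BB':h=\int\BB:h-\sum_a\phi_am_a=\int\BB:(h-\theta h_{\Gamma_t})+O(G),
\end{equation*}
which completes the proof of the proposition.\qed

\section{Proof of Theorem \ref{thm1}}\label{proof1}

\begin{proof}[Proof of Theorem \ref{thm1} (a)]
We apply Proposition \ref{main} with $h=h[s]$, $\theta=4\pi$, $E_0=E_\delta(s(0))$, and $\kappa=\eta+\alpha+\delta$. The assumption \eqref{hyp1} follows from \eqref{data1}, and \eqref{hyp2} holds because $h\geq0$. By \eqref{energy},
\begin{equation*}
D(t)=\frac\delta2\|\nabla^ks(t)\|_{L^2}^2+\alpha\int_0^t\|\partial_ts\|_{L^2}^2\,dt'\geq0.
\end{equation*}
To check \eqref{hyp3} we estimate the last two terms in \eqref{law1}. The first satisfies
\begin{equation*}
\alpha\int_0^t\!\!\int|\partial_ts||V||\nabla s|\lesssim\|V\|_{L^\infty}\sqrt{\alpha D(t)}.
\end{equation*}
In the second, the term with $k+1$ derivatives on $s$ is $\frac12\int V_l\partial_l|\nabla^ks|^2=0$. Hence
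\begin{equation*}
\delta\Big|\int\nabla^ks\cdot\nabla^k(V_l\partial_ls)\Big|\lesssim\delta\|V\|_{C^k}\|\nabla s\|_{H^{k-1}}^2\lesssim\|V\|_{C^k}(D+\delta).
\end{equation*}
Thus \eqref{hyp3} holds, with $K$ independent of $\alpha$, $\delta$, and $\eta$. The bound \eqref{concl1} follows from \eqref{concl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} (b)]
Let $\mathcal{Q}(s)=s\cdot\LL s-\frac12\LL|s|^2$. This is a sum of products of two derivatives of $s$, each of positive order, and of total order $2$ or $2k$. For maps into the sphere, \eqref{reg} is equivalent to
\begin{equation}\label{parab}
(1+\alpha^2)\partial_ts=\alpha\LL s+s\times\LL s-\alpha\mathcal{Q}(s)s.
\end{equation}
As a system for $\R^3$-valued functions, \eqref{parab} is strongly parabolic, since the symmetric part of $e\mapsto\alpha e+s\times e$ is $\alpha I$. It therefore has a local classical solution, which can be continued for as long as its Sobolev norms stay bounded. The function $b=|s|^2-1$ solves $(1+\alpha^2)\partial_tb=\alpha\LL b-2\alpha\mathcal{Q}(s)b$, so it vanishes identically.

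In the rest of the proof the constants may depend on $\alpha$, $\delta$, and $f$. By \eqref{energy}, $\partial_ts$ is bounded in $L^2_{t,x}$, and $\nabla s$ is bounded in $H^{k-1}\subset L^\infty$. For a multi-index $\beta$ of length $m$ we write
\begin{equation*}
(1+\alpha^2)\partial_t\partial^\beta s=-\delta\alpha(-\Delta)^k\partial^\beta s-\delta\,s\times(-\Delta)^k\partial^\beta s+F_\beta.
\end{equation*}
Every term of $F_\beta$ has at most $m+2k$ derivatives, and those with exactly $m+2k$ have at least two differentiated factors. Since $s,\nabla s\in L^\infty$, Moser's inequality gives $\|F_\beta\|_{L^2}\lesssim\|\nabla s\|_{H^{m+2k-2}}$. We take the inner product with $(-\Delta)^k\partial^\beta s$, which eliminates the cross product, and sum over $\beta$. By interpolation,
\begin{equation*}
\frac{d}{dt}\sum_{|\beta|=m}\|\nabla^k\partial^\beta s\|_{L^2}^2\leq-c\|\nabla^{m+2k}s\|_{L^2}^2+C\|\nabla s\|_{H^{m+2k-2}}^2\leq C_m.
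\end{equation*}
Thus all the Sobolev norms of $s-Q$ are bounded on bounded time intervals, and the solution is global.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{proof2}

In this section we write
\begin{equation*}
\ell=|\log\va|,\qquad\kappa_\va=(\log\ell)/\ell.
\end{equation*}
For real vectors $X,Y$ we set $g(X,Y)=g_{jl}X_jY_l$ and $\om(X,Y)=\om_{jl}X_jY_l$. If $Z=X+iY$ then
\begin{equation}\label{ZZ}
(\overline Z\otimes Z):h=g(X,X)+g(Y,Y)-2\om(X,Y).
\end{equation}

The matrix $h_\va[u]$ is not pointwise nonnegative, because of the factor $\ell^{-1}$ in \eqref{hu}. We show that it is almost nonnegative in the sense of \eqref{hyp2}. With an unspecified error $o(1)$, this follows from \eqref{ZZ} and the product estimate in \cite{SaSe}. To obtain a rate we use the following estimate of Jerrard and Soner \cite[Theorem 2.1]{JeSo}.

\begin{lemma}\label{JS}
There is an absolute constant $C$ with the following property. Assume $v\in H^1_{\mathrm{loc}}(\R^2:\C)$, $\phi$ is a compactly supported Lipschitz function, $\lambda\in(1,2]$, and $\va'\in(0,1/2]$. Let
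\begin{equation*}
\mu=\frac1{|\log\va'|}\int_{\supp\phi}\frac{|\nabla v|^2}2+\frac{(1-|v|^2)^2}{4\va'^2}.
\end{equation*}
Then
\begin{equation*}
\Big|\int\phi\det\nabla v\Big|\leq\lambda\mu\|\phi\|_{L^\infty}+C(\va')^{\frac{\lambda-1}{12\lambda}}(1+\mu)(1+|\supp\phi|)\|\phi\|_{C^{0,1}}.
\end{equation*}
\end{lemma}

\begin{proposition}\label{almost}
For any $E,R\geq1$ there are constants $C$ and $\va_0>0$ such that, if $\va\leq\va_0$ and $\mathcal{E}_\va(u)\leq E$, then
\begin{equation*}
\int\BB:h_\va[u]\geq-C\kappa_\va\|\BB\|_{C^1}
\end{equation*}
for any Hermitian $\BB\in C_c^\infty(B_{2R})$ with $\BB\geq0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{almost}]
We may assume that $\|\BB\|_{C^1}=1$. Let $\widetilde u=u/\max(1,|u|)$. Passing from $u$ to $\widetilde u$ decreases $g$ as a quadratic form, and $\Re\BB\geq0$. It changes $\Im(\overline u\nabla u)$ by at most $2(|u|-1)_+|\nabla u|$, whose $L^1$ norm is $O(\va\ell)$. In view of \eqref{current} we may therefore assume that $|u|\leq1$. Let
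\begin{equation*}
\va'=\va\ell,\qquad w=\frac{(1-|u|^2)^2}{4\va'^2}.
\end{equation*}
The lower bound on $W$ shows that $\int w\lesssim\ell^{-1}$.

\medskip
\textbf{Step 1.} Let $X,Y\in\R^n$ be constant vectors with $|X|+|Y|\lesssim1$ and $|X\wedge Y|\geq\ell^{-2}$. Let $\phi$ be a Lipschitz function supported in $B_{3R}$, with $0\leq\phi\leq1$ and $|\nabla\phi|\lesssim\ell$. We claim that
\begin{equation}\label{slice}
\begin{split}
2\Big|\int\phi\,\om(X,Y)\Big|&\leq(1+C\kappa_\va)\int\phi\,\big[g(X,X)+g(Y,Y)\big]\\
&\quad+C\ell^{-1}\int\phi w+C\ell^{-n-1}.
\end{split}
\end{equation}

Let $M=\lceil\ell^{n+1}\rceil$ and decompose
\begin{equation*}
\phi=\sum_{m=1}^M\phi_m,\qquad\phi_m=\min\big((\phi-\tfrac{m-1}M)_+,\tfrac1M\big).
\end{equation*}
Then $\|\phi_m\|_{L^\infty}\leq1/M$ and $M^{-1}\sum_m\mathbf{1}_{\supp\phi_m}\leq\phi+1/M$.

For $x$ orthogonal to $X$ and $Y$, $|x|\leq3R$, consider the function $v(a,b)=u(x+aX+bY)$. For almost every $x$ it belongs to $H^1_{\mathrm{loc}}(\R^2)$, and
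\begin{equation*}
\det\nabla v=\om(X,Y),\qquad|\nabla v|^2=\ell\big[g(X,X)+g(Y,Y)\big].
\end{equation*}
In the coordinates $(a,b)$ the function $\phi_m$ has Lipschitz norm $O(\ell)$, and its support has area $O(\ell^2)$. We apply Lemma \ref{JS} with $\lambda=1+48(2n+5)\kappa_\va$. For small $\va$ we have $\lambda\leq2$ and
\begin{equation*}
(\va')^{\frac{\lambda-1}{12\lambda}}\leq\ell^{-2n-5},\qquad\frac{\lambda\ell}{|\log\va'|}\leq1+C\kappa_\va.
\end{equation*}

We multiply by $|X\wedge Y|$, integrate in $x$, and sum over $m$. Since $|X\wedge Y|\,da\,db\,dx$ is the Lebesgue measure of $\R^n$, the main terms add up to at most
\begin{equation*}
(1+C\kappa_\va)\int\Big(\phi+\frac1M\Big)\Big[\frac{g(X,X)+g(Y,Y)}2+\frac w\ell\Big].
\end{equation*}
Since $\int|X\wedge Y|(1+\mu)\,dx\lesssim1$, the error terms add up to $O(M\ell^{-2n-5}\ell^3)=O(\ell^{-n-1})$. This proves \eqref{slice}.

\medskip
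\textbf{Step 2.} Let $\{\phi_q\}$ be a smooth partition of unity on $B_{2R}$, with $0\leq\phi_q$ and $\sum_q\phi_q\leq1$ everywhere. We take it to consist of $O(\ell^n)$ functions with $|\nabla\phi_q|\lesssim\ell$, supported in boundedly overlapping balls $B(x_q,\ell^{-1})$.

Each matrix $\BB(x_q)\geq0$ is a sum of $n$ matrices of the form $\overline Z\otimes Z$, $Z=X+iY$. We move each $Z$ by $O(\ell^{-1})$ so that both singular values of the $n\times2$ matrix $(X,Y)$ are at least $\ell^{-1}$. Let $\BB_q$ be the resulting sum, so that $|\BB_q-\BB(x_q)|\lesssim\ell^{-1}$. By \eqref{ZZ} and \eqref{slice},
\begin{equation*}
\sum_q\int\phi_q\BB_q:h_\va[u]\geq-C\kappa_\va\int\tr g-C\ell^{-1}\geq-C\kappa_\va.
\end{equation*}

The remainder $\BB'=\sum_q\phi_q(\BB-\BB_q)$ satisfies $|\BB'|\lesssim\ell^{-1}$ and $|\nabla\BB'|\lesssim1$. Its real part is paired with $g$ and contributes $O(\ell^{-1})$. For its imaginary part we apply \eqref{slice} with $X,Y$ two coordinate vectors and $\phi=c\ell(\Im B'_{jl})_\pm$, where $c>0$ is small. This contribution is also $O(\ell^{-1})$, which completes the proof.
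\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We apply Proposition \ref{main} with $h=h_\va[u]$, $\theta=\pi$, $E_0=\mathcal{E}_\va(u(0))$, and $\kappa=\eta+C\kappa_\va$. The assumption \eqref{hyp1} follows from \eqref{data2}. We have $D\geq0$ by the energy inequality, and \eqref{hyp2} holds by Proposition \ref{almost}. The left-hand side of \eqref{hyp3} vanishes, by \eqref{law2}. The bound \eqref{concl2} follows from \eqref{concl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In $\R^3$ the vector $(\om_{23},\om_{31},\om_{12})$ equals $\frac12\mathrm{curl}\,\Im(\overline u\nabla u)$, and the vector corresponding to $\Omega$ is $\partial_\sigma\gamma$. Fix any large $R$. We apply Proposition \ref{almost} to $\chi_R(CI\pm i\Phi)$, where $\Phi\in C_c^\infty(B_R)$ is real and antisymmetric, with $\|\Phi\|_{C^1}\leq1$. This shows that $\|\om[u_\va(0)]\|_{-1}$ is bounded. By the Arzel\`a--Ascoli theorem, convergence in $\mathcal{D}'$ at $t=0$ then implies convergence in the norm $\|\cdot\|_{-2}$. Thus \eqref{data2} holds with $\eta\to0$, and the conclusion follows from \eqref{concl2}.
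\end{proof}

\section{Weak solutions of the skew mean curvature flow}\label{weak}

For $n\geq4$ smooth solutions of \eqref{smcf} need not be global; for example, products of spheres of different dimensions can collapse in finite time \cite{KhYa}. Proposition \ref{main} leads to a notion of weak solution that exists for all time. For $n=3$ such a notion, based on varifolds, was introduced in \cite{JeSm1}.

Let $\Gamma_0$ be a smooth compact oriented submanifold of codimension two, with multiplicity one. A \emph{weak flow} starting from $\Gamma_0$ is a weakly measurable family $h(t)=g(t)+i\om(t)$, $t\geq0$, of Hermitian matrix-valued measures with the following properties:
\begin{itemize}
\item $\om\in C([0,\infty):\mathcal{D}')$ and $\om(0)=\om_{\Gamma_0}$;
\item for almost every $t$ we have $h(t)\geq0$, $d\om(t)=0$, and $\frac12\int\tr g(t)\leq|\Gamma_0|$;
\item the identity \eqref{law2} holds, in integrated form, for all test forms.
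\end{itemize}

\begin{theorem}\label{thmweak}
For any $n\geq3$ and any $\Gamma_0$ there is a weak flow starting from $\Gamma_0$. If $\Gamma_t$ is a filament flow on $[0,T]$, then every weak flow starting from $\Gamma_0$ satisfies $\om(t)=\om_{\Gamma_t}$ for all $t\in[0,T]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmweak}]
Proposition \ref{main}, with $\theta=1$, $E_0=|\Gamma_0|$, $\kappa=0$, and $R$ arbitrary, gives $h(t)=h_{\Gamma_t}$ for almost every $t\in[0,T]$. The second claim follows by the continuity of $\om$.

For existence, fix $W$ such that the nonlinearity in \eqref{GP} is globally Lipschitz. Let $u_\va$ be the global solutions with the data of Proposition \ref{data}, and let $g^\va+i\om^\va=\pi^{-1}h_\va[u_\va]$. Then $\frac12\int\tr g^\va(t)\leq|\Gamma_0|+o(1)$, uniformly in $t$. As in the proof of Corollary \ref{cor}, the norms $\|\om^\va(t)\|_{-1}$ are bounded for each $R$. By \eqref{law2}, the functions $\om^\va$ are uniformly Lipschitz in time for the norm $\|\cdot\|_{-2}$.

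Along a subsequence, therefore, $g^\va$ converges weak-$*$ in the dual of $L^1([0,\infty):C_0)$, and $\om^\va(t)$ converges in $\mathcal{D}'$, locally uniformly in $t$. The limit $h$ is nonnegative, by Proposition \ref{almost}. The other conditions are linear in $h$ and pass to the limit.
\end{proof}

\appendix
\section{Proof of Proposition \ref{data}}\label{appendix}

We recall first the standard construction of a smooth function $\Psi:\R^n\to\C$ such that
\begin{equation}\label{Psi}
\Psi^{-1}(0)=\Gamma_0,\qquad\overline{\nabla\Psi}\otimes\nabla\Psi=\overline\nu\otimes\nu\ \text{ on }\Gamma_0,\qquad\Psi=1\ \text{ near infinity}.
\end{equation}
The normal bundle $\mathcal{N}$ of $\Gamma_0$, with the complex structure $J$, is a Hermitian line bundle. On a tube around $\Gamma_0$ the displacement $y$ is a section of $p^*\mathcal{N}$ that vanishes only on $\Gamma_0$. We use this section to glue $p^*\mathcal{N}$ to the trivial line bundle over $(\R^n\cup\{\infty\})\setminus\Gamma_0$.

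The result is a line bundle over $\mathbb{S}^n$, with a section that vanishes exactly on $\Gamma_0$. The bundle is trivial, since $H^2(\mathbb{S}^n;\mathbb{Z})=0$. We extend the metric from the tube and choose a unitary trivialization. The section then becomes a function with the first two properties in \eqref{Psi}. Near infinity this function has a smooth logarithm, and cutting off the logarithm gives the third property.

Let $\Pi(z)=(2\Re z,2\Im z,1-|z|^2)/(1+|z|^2)$ and define
\begin{equation*}
f_\va=\Pi(\Psi/\va),\qquad u_{0,\va}=\frac{\sqrt{1+\va^2}\,\Psi}{\sqrt{|\Psi|^2+\va^2}}.
\end{equation*}
With $K_\va(z)=\va^2(\va^2+|z|^2)^{-2}$, a direct computation shows that
\begin{equation*}
h[f_\va]=4K_\va(\Psi)\,\overline{\nabla\Psi}\otimes\nabla\Psi,\qquad\om[u_{0,\va}]=\frac{1+\va^2}4\,\om[f_\va].
\end{equation*}

Let $\BB$ be a matrix with $\|\BB\|_{C^2}\leq1$, and let $r_1>0$ be small. By the coarea formula,
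\begin{equation*}
\int\BB:h[f_\va]=4\int_{|z|\leq r_1}K_\va(z)F(z)\,dz+O(\va^2),
\end{equation*}
where
\begin{equation*}
F(z)=\int_{\{\Psi=z\}}\frac{\BB:(\overline{\nabla\Psi}\otimes\nabla\Psi)}{|\nabla\Re\Psi\wedge\nabla\Im\Psi|}\,d\HH^{n-2}.
\end{equation*}
The function $F$ is bounded in $C^2$, and $F(0)=\int\BB:h_{\Gamma_0}$. The kernel $K_\va$ is radial and has integral $\pi$, and its second moment on $\{|z|\leq r_1\}$ is $O(\va^2|\log\va|)$. Hence
\begin{equation*}
\int\BB:h[f_\va]=4\pi\int\BB:h_{\Gamma_0}+O(\va^2|\log\va|).
\end{equation*}
This gives the bounds on the vorticity in both \eqref{data1} and \eqref{data2}.

Taking $\BB=I/2$ we get $\frac12\|\nabla f_\va\|_{L^2}^2=4\pi L+O(\va^2|\log\va|)$. Moreover $|\nabla^kf_\va|\lesssim\va(\va+\rho)^{-k-1}$ on a fixed compact set, and $\nabla f_\va=0$ outside it. Thus $\|\nabla^kf_\va\|_{L^2}^2\lesssim\va^{2-2k}$, which proves \eqref{data1}.

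Finally, $|\nabla u_{0,\va}|\lesssim(\va+\rho)^{-1}$ and $W(|u_{0,\va}|^2)\lesssim\va^4(\va+\rho)^{-4}$. In the region $\va\leq\rho\leq r_1$ we have the sharper bound
\begin{equation*}
|\nabla u_{0,\va}|^2\leq\rho^{-2}\big(1+C\rho+C\va^2\rho^{-2}\big).
\end{equation*}
Integrating in tubular coordinates gives $\mathcal{E}_\va(u_{0,\va})\leq\pi L+C/|\log\va|$, which proves \eqref{data2}.\qed

\end{document}
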